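# The Tracy–Widom β distribution: both tails for every β, and a Painlevé II formula for every even β

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Borot–Eynard–Majumdar–Nadal conjecture for the left tail of the Tracy–Widom distribution $F_\beta$, including its constant, for every $\beta>0$. We also prove the Borot–Nadal conjecture for the right tail, and obtain expansions to all orders in both tails. For every even $\beta=2n$, we express $F_\beta$ through an explicit $n\times n$ linear system whose coefficients are polynomials in $t$, the Hastings–McLeod function and its derivative.

## 1. Introduction

Let $F_\beta$ be the limiting distribution function of the largest particle of the Gaussian β-ensemble, normalized as in [RRV]. Throughout,
$$\theta=\beta/2,\qquad \gamma=\tfrac18(\theta+\theta^{-1}-3).$$

### Previous results

For $\beta=1,2,4$, Tracy and Widom [TW] expressed $F_\beta$ through the Hastings–McLeod solution
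$$u''=tu+2u^3,\qquad u(t)\sim\operatorname{Ai}(t)\quad(t\to+\infty).$$
The left-tail constants in these cases were proved by Deift, Its and Krasovsky [DIK] and by Baik, Buckingham and DiFranco [BBD].

For general β, the best results I know of are
$$\log F_\beta(-s)\sim-\frac{\beta s^3}{24},\qquad 
1-F_\beta(s)=s^{-3\beta/4}e^{-\frac23\beta s^{3/2}+O(\sqrt{\log s})},$$
due to Ramírez, Rider and Virág [RRV] and to Dumaz and Virág [DV], respectively. Exact asymptotics were predicted non-rigorously by Borot, Eynard, Majumdar and Nadal [BEMN] and by Borot and Nadal [BN].

Bloemendal and Virág [BV] characterized $F_\beta$ by a linear PDE, and asked whether its link with Painlevé II extends beyond $\beta=2,4$. Rumanov [R1, R2] found a Lax pair for even β and a conditional formula for $\beta=6$, which was studied further in [GIKM]. Li [Li] analysed the associated linear system for $\beta=6$, selected the relevant solution, and checked the left-tail constant numerically. Its and Prokhorov [IP] treat $\beta=6$ by a $6\times6$ Riemann–Hilbert problem. They list the rigorous evaluation of the constant, and the extension to all even β, as open problems.

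### New results

**Theorem 1 (left tail).** For every $\beta>0$ there are constants $\ell_j^-$ such that, for every $J\ge1$, as $s\to+\infty$,
$$F_\beta(-s)=e^{\chi}s^\gamma\exp\Big(-\frac{\beta s^3}{24}+\frac{\sqrt2}{3}(\theta-1)s^{3/2}\Big)\Big(1+\sum_{j=1}^{J-1}\ell_j^-s^{-3j/2}+O(s^{-3J/2})\Big).$$
With $\gamma_E$ denoting Euler's constant,
$$\chi=\frac{\gamma_E}{12\theta}+\Big(\frac{17}8-\frac{25}{24}(\theta+\theta^{-1})\Big)\log2-\frac{\log\theta}2-\frac{\log2\pi}4+\theta\Big(\frac1{12}-\zeta'(-1)\Big)+I_\theta,$$
$$I_\theta=\int_0^\infty\frac{\mathcal B(y)}{e^{\theta y}-1}\,dy,\qquad \mathcal B(y)=\frac1{y^2}\Big(\frac y{e^y-1}-1+\frac y2-\frac{y^2}{12}\Big).$$

**Theorem 2 (right tail).** For every $\beta>0$ there are constants $\ell_j^+$ such that, for every $J\ge1$, as $s\to+\infty$,
$$1-F_\beta(s)=\frac{\Gamma(\beta/2)}{2\pi(4\beta)^{\beta/2}}\,s^{-3\beta/4}e^{-\frac23\beta s^{3/2}}\Big(1+\sum_{j=1}^{J-1}\ell_j^+s^{-3j/2}+O(s^{-3J/2})\Big).$$

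The cases $J=1$ are the two conjectures as stated in [IP]. The coefficients $\ell_j^\pm$ are determined by the recursions (5.2) and (6.1). We do not prove that these recursions agree at all orders with the loop equations of [BEMN, BN].

For the third theorem put $v=u'^2-tu^2-u^4=F_2'/F_2$. Set $f_0=1$, $g_0=0$, $f_j=0$ for $j<0$, and
$$\begin{aligned}g_{j+1}&=uf_j-g_j',\\ (j+1)f_{j+1}&=-vf_j-ug_j+(j-1)tf_{j-1}-(j-1)(j-2)f_{j-2}.\end{aligned}\tag{1.1}$$
For $j\ge1$ these are polynomials in $t,u,u'$ that vanish at $u=u'=0$. The first are $f_1=-v$, $g_1=u$, $f_2=(v^2-u^2)/2$ and $g_2=-uv-u'$.

**Theorem 3 (even β).** Let $n\ge1$ be an integer. Consider the linear system for $(a,b_0,\dots,b_{n-2})$
$$\begin{aligned}na'&=va-\sum_{m=0}^{n-2}g_{m+1}b_m,\\ nb_m'&=(n-1-m)b_{m-1}+(m+1)tb_{m+1}-(m+1)(m+2)b_{m+2},\end{aligned}\tag{1.2}$$
where $b_m=0$ for $m>n-2$ and $b_{-1}=-ua-\sum_{m=0}^{n-2}f_{m+1}b_m$. It has exactly one solution with $a\to1$ and $b_m=O(e^{-\frac23t^{3/2}})$, $0\le m\le n-2$, as $t\to+\infty$. For this solution,
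$$F_{2n}(n^{-2/3}t)=a(t)\qquad\text{for all }t\in\mathbb R.$$

For $n=1,2$ this gives the formulas of Tracy and Widom. For $n=3$, the substitution $(\phi_0,\phi_1,\phi_2)=F_2^{-1/3}(a-ub_1,\,-2b_1,\,b_0-vb_1)$ gives Li's system. The proof also yields the spiked distributions of [BV]; see (7.3).

### Method

The Bloemendal–Virág equation belongs to a family of quartic Schrödinger equations with a parameter μ. For large μ the evolution is adiabatic on the *whole* time axis, so the connection constant between $t=+\infty$ and $t=-\infty$ can be computed up to a factor $1+o(1)$ (§3). A positive integral operator lowers μ by θ and multiplies this constant by an exact Gamma factor (§4). Descending from $\mu=\infty$ gives χ.

The Schrödinger form of the equation appears in [BN], and its interpretation as quantum Painlevé II is used in [R1]. Our integral operator is a version of Nagoya's Bäcklund transformations by fractional calculus [N]. The change of measure in §5 follows an idea used in [VV, RRZ] for the bulk and the hard edge, where the constants were left undetermined. The ansatz in §7 extends those of [BV, GIKM].

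## 2. The equations

Put $V(x)=x^3/3-tx$ and
$$\mathcal L_\alpha=\theta\partial_t+\partial_x^2+(t-x^2)\partial_x+\alpha x.$$
After rescaling, [BV, Theorem 1.7] reads as follows.

**Theorem BV.** The equation $\mathcal L_0\mathcal F=0$ has a unique bounded solution on $\mathbb R^2$ such that $\mathcal F\to1$ as $x,t\to+\infty$ together, and $\mathcal F\to0$ as $x\to-\infty$ with $t$ bounded above. Moreover,
$$F_\beta(t)=\mathcal F(+\infty,\theta^{2/3}t).\tag{2.1}$$

For $\mu=\alpha+1-\theta/2$, the equation $\mathcal L_\alpha(e^{V/2}\psi)=0$ is equivalent to
$$\theta\psi_t=H_\mu\psi,\qquad H_\mu=-\partial_x^2+U,\qquad U=\tfrac14(x^2-t)^2-\mu x.\tag{$E_\mu$}$$
A *solution* of $(E_\mu)$ will mean a smooth function of $t$ with values in the real Schwartz space $\mathcal S$.

The operators $H_\mu$ are self-adjoint, bounded below and polynomial in $t$. The domains of their powers do not depend on $t$ and have intersection $\mathcal S$. Standard parabolic theory [T] therefore applies. Data in $L^2$ at time $T$ determine a unique solution for $t<T$, which is smooth up to $T$ if the data lie in $\mathcal S$. The propagators are bounded on $L^2$, and they preserve positivity by the Feynman–Kac formula.

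Norms are in $L^2(\mathbb R)$, as is any $o(1)$ added to one of the following unit vectors:
$$\Omega(z)=\pi^{-1/4}e^{-z^2/2},\quad \Omega_t^+(x)=t^{1/8}\Omega\big(t^{1/4}(x-\sqrt t)\big),\quad \Omega_s^-(x)=(s/2)^{1/8}\Omega\big((s/2)^{1/4}x\big).$$
Define $Z_\mu^\pm$ by
$$\begin{aligned}\theta\log Z_\mu^+(t)&=\tfrac23(1-\mu)t^{3/2}+\Big(\frac{\theta^2}{16}-\frac{(\mu-1)(\mu-2)}4\Big)\log t,\\ \theta\log Z_\mu^-(s)&=-\frac{s^3}{12}-\frac{\sqrt2}3s^{3/2}+\Big(\frac{\mu^2}2-\frac38\Big)\log s.\end{aligned}$$

## 3. The connection problem for large μ

**Proposition 4.** Let $\mu\ge1$.

1. There is a solution $\psi^\mu\ge0$ of $(E_\mu)$ on $\mathbb R$ with $\psi^\mu(t)=Z_\mu^+(t)(\Omega_t^++o(1))$ as $t\to+\infty$.
2. Every solution on $\mathbb R$ with $\|\psi(t)\|\le Z_\mu^+(t)e^{o(t^{3/2})}$ as $t\to+\infty$ is a multiple of $\psi^\mu$.
3. For all large μ, $\psi^\mu(-s)=\kappa(\mu)Z_\mu^-(s)(\Omega_s^-+o(1))$ as $s\to+\infty$, where
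$$\begin{aligned}\theta\log\kappa(\mu)={}&-\frac{\mu^2}2\log\mu+\frac34\mu^2+\frac\mu2(\log\mu-1)-\frac32\mu\log2\\&+\frac{\theta^2-2}{24}\log\mu+\frac{11-\theta^2}{24}\log2+O(\mu^{-1/2}).\end{aligned}\tag{3.1}$$

*Proof.* The constants $C$, and those in the terms $O(h^k)$ below, depend only on θ.

**Step 1: the moving frame.** Let $q>0$ be the root of $t=q^2-\mu/q$. Put
$$\omega=\Big(q^2+\frac\mu{2q}\Big)^{1/2},\qquad\rho=\frac q\omega\in(0,1),\qquad h=\omega^{-3/2}.$$
Then $U'(q)=0$, $\ \omega^2\ge(\mu^{2/3}+|t|)/C$, $\ t=(3\rho^2-2)\omega^2$ and $1-\rho^2=\mu h^2/(2\rho)$. The $t$-derivatives are
$$\dot q=\frac q{2\omega^2},\qquad\dot\omega=\frac{3\rho^2-1}{4\omega},\qquad\dot\rho=\frac{3\rho(1-\rho^2)}{4\omega^2}.\tag{3.2}$$
Let $e_2=\big(3+(\theta^2-11)\rho^2\big)/16$, and define
$$\theta\Lambda=-\frac{\mu^3}{12q^3}-\frac23\mu q^3+\Big(\frac38-\frac{\mu^2}2\Big)\log q+\frac23t\omega+\mu\operatorname{artanh}\rho+\frac{11-\theta^2}{24}\log(1-\rho^2)-c_+,$$
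$$c_+=-\mu^2+\frac\mu2+\frac\mu2\log\frac8\mu+\frac{11-\theta^2}{24}\log\frac\mu2.$$
By (3.2), $\theta\dot\Lambda=U(q)+\omega+e_2\omega^{-2}$.

As $t\to+\infty$ with μ fixed, we have $q^3=t^{3/2}+\frac32\mu+o(1)$, $\ t\omega=t^{3/2}+\frac34\mu+o(1)$ and $1-\rho^2\sim\mu/(2t^{3/2})$. As $t=-s\to-\infty$, we have $(\mu/q)^3=s^3+3\mu^2+o(1)$, $\ \omega=\sqrt{s/2}+o(1/s)$ and $\rho\to0$. Hence
$$e^{\Lambda(t)}\sim Z_\mu^+(t),\qquad e^{\Lambda(-s)}\sim e^{(c_--c_+)/\theta}Z_\mu^-(s),\qquad c_-=-\frac{\mu^2}4-\Big(\frac{\mu^2}2-\frac38\Big)\log\mu.\tag{3.3}$$
In these two limits, $\omega^{1/4}\Omega(\sqrt\omega(x-q))=\Omega^\pm+o(1)$.

Write $\psi=e^\Lambda\omega^{1/4}\phi(z)$ with $z=\sqrt\omega(x-q)$. Use the time τ defined by $d\tau=-\omega\,dt/\theta$, so that τ increases as $t$ decreases. Equation $(E_\mu)$ becomes $\phi_\tau=-A\phi$, where $A=A_0+hA_1+h^2A_2$ and
$$A_0=-\partial_z^2+z^2-1,\qquad A_1=\rho\Big(z^3+\frac\theta2\partial_z\Big),\qquad A_2=\frac{z^4}4-\frac\theta8(3\rho^2-1)\Big(z\partial_z+\frac12\Big)-e_2.$$
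By (3.2), $h_\tau=O(h^3)$ and $\rho_\tau=O(h^2)$.

**Step 2: a gap.** We claim that there is $h_0=h_0(\theta)>0$ such that
$$\langle\varphi,A\varphi\rangle\ge\tfrac14\|\varphi\|^2\qquad\text{if }\varphi\perp\Omega\text{ and }h\le h_0.\tag{3.4}$$
The symmetric part of $A$ is $-\partial_z^2+W-1-h^2e_2$, where
$$W=z^2\big[(\rho+hz/2)^2+1-\rho^2\big].$$
If the bracket is less than $1/100$, then $\rho>0.99$ and $|hz/2|>0.89$, so
$$W\ge z^2(1-\rho^2)\ge h^2z^2/2>3/2.$$
Thus $W\ge3/2$ for $|z|\ge13$ in all cases. Also $W\to z^2$ locally uniformly as $h\to0$.

Suppose that $h_k\to0$ and that unit vectors $\varphi_k\perp\Omega$ satisfy $\int(\varphi_k'^2+W_k\varphi_k^2)\le4/3$. A subsequence converges weakly in $H^1$, and strongly in $L^2_{\rm loc}$, to some $\varphi\perp\Omega$. Split the integral at $|z|=L$ and let $L\to\infty$. This gives
$$\tfrac43\ge\int(\varphi'^2+z^2\varphi^2)+\tfrac32(1-\|\varphi\|^2)\ge3\|\varphi\|^2+\tfrac32(1-\|\varphi\|^2)\ge\tfrac32.$$
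This contradiction proves (3.4).

From now on we work on a time interval $I$ on which $h\le h_0$, decreasing $h_0$ when needed. For large μ we take $I=\mathbb R$. Otherwise we take $I=[t_0,\infty)$.

**Step 3: an almost conserved quantity.** Put
$$\Omega_1=-\rho\Big(\frac{z^3}6+\frac z2+\frac{\theta z}4\Big)\Omega.$$
Then $A_0\Omega_1=-A_1^*\Omega$. Gaussian moments give
$$\langle\Omega,A_1^*\Omega_1+A_2^*\Omega\rangle=-\frac{11-\theta^2}{16}\rho^2+\frac3{16}-e_2=0.$$
So $A_0\Omega_2=-A_1^*\Omega_1-A_2^*\Omega$ has a solution $\Omega_2$ that is Ω times a polynomial in $z$ and ρ.

Let $\Omega^*=\Omega+h\Omega_1+h^2\Omega_2$. Both $A^*\Omega^*$ and $\partial_\tau\Omega^*$ have norm $O(h^3)$. Therefore $c^*=\langle\Omega^*,\phi\rangle$ satisfies
$$|c_\tau^*|\le Ch^3\|\phi\|.\tag{3.5}$$
The total error is small:
$$\int h^3\,|d\tau|=\theta^{-1}\int_{\mathbb R}\omega^{-7/2}dt\le C\mu^{-1/2}.\tag{3.6}$$

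**Step 4: existence.** Let $c=\langle\Omega,\phi\rangle$ and $d=\|\phi-c\Omega\|$. Since $\|A\Omega\|+\|A^*\Omega\|\le C_1h$, (3.4) gives
$$|c_\tau|\le C_1h(|c|+d),\qquad d_\tau\le-\tfrac14d+C_1h|c|\quad\text{where }d>0.\tag{3.7}$$
While $0<d\le|c|$, it follows that $(d/|c|)_\tau\le-\frac14d/|c|+3C_1h$. For small $h_0$ we also have $|h_\tau|\le h/8$. Hence each of the conditions
$$d\le|c|,\qquad d\le25C_1h|c|$$
persists as τ increases. While the first holds, $|c_\tau|\le2C_1h|c|$, so a nonzero $c$ stays nonzero.

Fix a smooth cutoff $0\le\eta\le1$, supported in $[-\frac12,\frac12]$ and equal to 1 near 0. For large $T$, let $\psi^T\ge0$ be the solution with $\phi=\eta(hz)\Omega(z)$ at time $T$. Since $x=\omega(\rho+hz)$, the function $\psi^T(T)$ is supported in $x>0$.

For $t\in I$ with $t\le T$, we have $c>0$ and $d\le25C_1hc$. Thus $c^*=c(1+O(h))$, and (3.5) gives $|(\log c^*)_\tau|\le Ch^3$. Also $c^*(T)\to1$ as $T\to\infty$.

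Choose a sequence $T\to\infty$ along which $\psi^T$ converges weakly at every integer time. The propagators are bounded, so it converges weakly at every time to a solution $\psi^\mu\ge0$. On $I$ the limit satisfies
$$d\le Chc,\qquad|\log c|\le C\Big(h+\int_t^\infty\omega^{-7/2}dt'\Big).$$
With (3.3), this proves part 1.

If $I=\mathbb R$, then (3.5) and (3.6) show that $c$ tends to a limit $1+O(\mu^{-1/2})$ as $t\to-\infty$, while $d\to0$. By (3.3), $\theta\log\kappa(\mu)=c_--c_++O(\mu^{-1/2})$. This is (3.1).

**Step 5: uniqueness.** Let ψ be as in part 2, and fix $t_1\in I$. Subtract a multiple of $\psi^\mu$ to make $c(t_1)=0$.

Suppose that $d(t_1)>0$. The condition $d\le|c|$ persists as $t$ decreases, so $d>|c|$ for all $t\ge t_1$. There (3.7) gives $d_\tau\le-d/8$. Since $|\tau|\sim\frac2{3\theta}t^{3/2}$, the quantity $d$ grows at least like $e^{\delta t^{3/2}}$ for some $\delta>0$. This contradicts the hypothesis.

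Hence ψ is a multiple of $\psi^\mu$ at time $t_1$, and so on $(-\infty,t_1]$. Since $t_1$ is arbitrary, part 2 follows. ∎

## 4. Lowering μ

For $\alpha\ge0$, let $K_\alpha=K_\alpha(t)$ be the operator with kernel
$$k(x,y)=\pi^{-1/2}\Big(\frac{x+y}2\Big)^\alpha e^{-(V(x)+V(y))/2}\,\mathbf 1_{x+y>0}.$$
With $\sigma=x+y$,
$$V(x)+V(y)=\frac{\sigma^3}{12}-t\sigma+\frac{\sigma(x-y)^2}4.\tag{4.1}$$
Put
$$\lambda_\alpha^+=t^{\alpha/2-1/4}e^{\frac23t^{3/2}},\qquad\lambda_\alpha^-=\frac{2\Gamma(1+\alpha)}{\sqrt\pi}\,s^{-1-\alpha}.$$

**Lemma 5.**

1. $K_\alpha$ maps solutions of $(E_{\alpha+1+\theta/2})$ to solutions of $(E_{\alpha+1-\theta/2})$.
2. As $t\to+\infty$, $K_\alpha(\Omega_t^++o(1))=\lambda_\alpha^+(\Omega_t^++o(1))$. After division by $\lambda_\alpha^+t^{1/8}$, the left side is uniformly bounded and converges to $\Omega(z)$ locally uniformly in $z=t^{1/4}(x-\sqrt t)$.
3. As $t=-s\to-\infty$, $K_\alpha(\Omega_s^-+o(1))=\lambda_\alpha^-(\Omega_s^-+o(1))$.

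*Proof.* (1) Use σ as the integration variable. By (4.1), the exponential factor is at most $e^{t\sigma/2-\sigma^3/24}$. Its derivatives in $x$ and $t$ add only polynomial factors. So $K_\alpha$ acts on $\mathcal S$, smoothly in $t$.

We have
$$H_{\alpha+1}(e^{-V/2}\varphi)=e^{-V/2}\big(-\varphi''+(x^2-t)\varphi'-\alpha x\varphi\big).$$
Since $\sigma\partial_\sigma\sigma_+^\alpha=\alpha\sigma_+^\alpha$ as distributions, applying $H_{\alpha+1}$ to $k$ in $x$ or in $y$ gives the same result. Thus $K_\alpha$ commutes with $H_{\alpha+1}$. Also $\partial_tK_\alpha=\frac12(xK_\alpha+K_\alpha x)$. If $\theta\psi_t=(H_{\alpha+1}-\frac\theta2x)\psi$, it follows that $\theta(K_\alpha\psi)_t=(H_{\alpha+1}+\frac\theta2x)K_\alpha\psi$.

(2) In the variables $z,z'$, the kernel of $K_\alpha/\lambda_\alpha^+$ is uniformly bounded and converges locally uniformly to $\Omega(z)\Omega(z')$. By (4.1) and Laplace's method,
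$$\iint k^2=\pi^{-1/2}\int_0^\infty(\sigma/2)^{2\alpha}\sigma^{-1/2}e^{t\sigma-\sigma^3/12}d\sigma\sim(\lambda_\alpha^+)^2.$$
So the kernel also converges in $L^2(\mathbb R^2)$, which proves the first claim. Dropping the last term of (4.1) gives $\sup_x\|k(x,\cdot)\|\le C\lambda_\alpha^+t^{1/8}$. This bound and dominated convergence give the second claim.

(3) Here $k\le\pi^{-1/2}(\sigma/2)^\alpha e^{-s\sigma/2}\mathbf 1_{\sigma>0}$, so $\|K_\alpha\|\le\lambda_\alpha^-$ by Young's inequality. With $y=-x+2\xi/s$,
$$\frac{K_\alpha\Omega_s^-(x)}{\lambda_\alpha^-}=\frac1{\Gamma(1+\alpha)}\int_0^\infty\xi^\alpha e^{-\xi}e^{-(x^3+y^3)/6}\,\Omega_s^-(y)\,d\xi.$$
In this integral $x^3+y^3\ge0$. After the unitary rescaling $z=(s/2)^{1/4}x$, it converges pointwise to Ω by dominated convergence. Its norm is at most 1, so it converges in $L^2$. ∎

Let $\mu_k=1+(k-\frac12)\theta$. Put $\psi_k=\psi^{\mu_k}$ for $k\ge1$, and $\psi_0=K_0\psi_1$. The definitions give
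$$Z_{\mu_k}^+=\lambda_{k\theta}^+Z_{\mu_{k+1}}^+,\qquad Z_{\mu_k}^-=s^{-1-k\theta}Z_{\mu_{k+1}}^-.$$
By Lemma 5(1),(2) and Proposition 4(2),
$$\psi_k=K_{k\theta}\psi_{k+1}\qquad(k\ge0).\tag{4.2}$$
Start from a large $k$, where Proposition 4(3) applies, and descend using Lemma 5(3). For every $k\ge0$ this gives
$$\psi_k(-s)=\kappa_kZ_{\mu_k}^-(s)(\Omega_s^-+o(1)),\qquad\kappa_k=\frac{2\Gamma(1+k\theta)}{\sqrt\pi}\,\kappa_{k+1},\tag{4.3}$$
where $\kappa_k=\kappa(\mu_k)$ for large $k$.

Put $\mathcal F_k=\pi^{1/4}e^{V/2}\psi_k$, so that $\mathcal L_{k\theta}\mathcal F_k=0$.

**Lemma 6.** $\mathcal F_0$ is the function $\mathcal F$ of Theorem BV. In particular, $\mathcal F$ is nondecreasing in $x$.

*Proof.* We have
$$\mathcal F_0(x,t)=\pi^{-1/4}\int_{-x}^\infty e^{-V(y)/2}\psi_1(y,t)\,dy.$$
This is nonnegative and nondecreasing in $x$. By (4.3), $\|\psi_1(t)\|$ is bounded when $t$ is bounded above. The Cauchy–Schwarz inequality then gives the boundary condition at $x=-\infty$.

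As $t\to+\infty$,
$$e^{-V/2}\mathbf 1_{x>0}=\pi^{1/4}t^{-1/8}e^{t^{3/2}/3}(\Omega_t^++o(1)),\qquad Z_{\mu_1}^+=t^{1/8}e^{-t^{3/2}/3}.\tag{4.4}$$
Hence $\mathcal F_0(0,t)\to1$. It remains to prove that $\mathcal F_0\le1$.

Define $\mathcal F^T$ by the same integral, with $\psi_1$ replaced by the approximation $\psi^T$ from Step 4. Then $\mathcal L_0\mathcal F^T=0$. Since $\psi^T(T)$ is supported in $x>0$, (4.4) gives $\sup_x\mathcal F^T(x,T)\le1+o(1)$.

On a strip $t_1\le t\le T$ we have $\mathcal F^T\le Ce^{V/2}$. Moreover, $\mathcal L_0e^{C'(T-t)+x^3/4}\le0$ there if $C'$ is large. Apply the maximum principle with an arbitrarily small multiple of this barrier. It gives $\mathcal F^T\le\sup_x\mathcal F^T(x,T)$. Weak convergence of $\psi^T$ now yields $\mathcal F_0\le1$. ∎

**Lemma 7.** Put $L=\frac1{12}-\zeta'(-1)$. Then
$$\log\kappa_0=\theta L+\frac{\gamma_E}{12\theta}+I_\theta-\frac{\theta+\theta^{-1}+3}{12}\log\theta-\frac{\log2\pi}4+\Big(\frac34-\frac{25+\theta^2}{24\theta}\Big)\log2.$$

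*Proof.* Binet's formula reads
$$\log\Gamma(1+z)=(z+\tfrac12)\log z-z+\tfrac12\log2\pi+\frac1{12z}+\int_0^\infty e^{-zy}\mathcal B(y)\,dy.$$
Let $N=n+\frac12$. Up to $o(1)$, the sums over $1\le k\le n$ are
$$\sum k\log k=\Big(\frac{N^2}2-\frac1{24}\Big)\log N-\frac{N^2}4+L-\frac18,\qquad\sum k=\frac{N^2}2-\frac18,$$
$$\sum\log k=N\log N-N+\tfrac12\log2\pi,\qquad\sum\frac1k=\log N+\gamma_E.$$
Put $m=\theta N$ and
$$\Xi=\frac{m^2}2\log m-\frac34m^2+\frac m2(\log m-1)+\frac32m\log2-\frac{\theta^2-2}{24}\log m.$$
Summing Binet's formula gives
$$\sum_{k=0}^n\log\frac{2\Gamma(1+k\theta)}{\sqrt\pi}=\frac\Xi\theta+\theta L+\frac{\gamma_E}{12\theta}+I_\theta-\frac{\theta+\theta^{-1}+3}{12}\log\theta-\frac{\log2\pi}4+\frac34\log2+o(1).$$
Since $\mu_{n+1}=m+1$, (3.1) gives
$$\theta\log\kappa_{n+1}=-\Xi-\frac{25+\theta^2}{24}\log2+o(1).$$
By (4.3), $\log\kappa_0$ is the displayed sum plus $\log\kappa_{n+1}$. The terms Ξ cancel. ∎

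## 5. Proof of Theorem 1

Formula (4.3) determines $\mathcal F$ near $x=0$. We transport this information to $x=+\infty$. Fix $J\ge1$ and put $\nu=3J/2$.

**An approximate solution.** For $t=-s<0$ let
$$r_0=\sqrt{2s},\qquad r=\sqrt{x^2+2s},\qquad X=\frac x{r_0},\qquad w=\frac x{r+r_0}\in(-1,1).$$
Then $X=2w/(1-w^2)$, and
$$\partial_X=\frac{(1-w^2)^2}{2(1+w^2)}\partial_w,\qquad X\partial_X=\frac{w(1-w^2)}{1+w^2}\partial_w,\qquad xr\,\partial_x=r_0w\,\partial_w.$$
The function $E=(1+w)^{2-\theta}(1+w^2)^{-1/2}$ solves the transport equation
$$xr\frac{E_x}E=\frac{\theta-1}2(r-r_0)-\frac{x^2}{2r}+\mu_0x.$$
Define
$$G_0=s^{1/8}Z_{\mu_0}^-(s)\,e^{V/2-(r^3-r_0^3)/6}E.$$
The power of $s$ in $s^{1/8}Z_{\mu_0}^-$ is $s^\gamma$. Direct differentiation, using the transport equation, gives for $p=p(w,s)$
$$\frac{\mathcal L_0(G_0p)}{G_0}=-\theta p_s-\sqrt{2s}\,wp_w+\frac{\mathcal Np}s,\qquad\mathcal Np=E^{-1}\Big(\frac12\partial_X^2+\frac\theta2X\partial_X-\theta\gamma\Big)(Ep).\tag{5.1}$$
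The operator $\mathcal N$ preserves $C^\infty[-1,1]$, because the factors $1-w^2$ cancel the pole of $E_w/E$. Also
$$(\mathcal N1)(0)=\tfrac18(\theta^2-3\theta+1)-\theta\gamma=0.$$
We can therefore define $p_j\in C^\infty[-1,1]$ by $p_0=1$ and
$$\sqrt2\,wp_{j+1}'=(\mathcal N+\tfrac32j\theta)p_j,\qquad\big((\mathcal N+\tfrac32j\theta)p_j\big)(0)=0.\tag{5.2}$$
For $j\ge1$ the second condition fixes the constant of integration in $p_j$.

Set $p=\sum_{j=0}^Js^{-3j/2}p_j$ and $G=G_0p$. If $t_0$ is sufficiently negative, then for $t\le t_0$ and all $x$,
$$G>0,\qquad\varepsilon:=\mathcal L_0G/G=O(s^{-1-\nu}).$$

**The ratio $R=\mathcal F/G$.** It satisfies
$$\theta R_t+R_{xx}+bR_x+\varepsilon R=0,\qquad b=-xr+2\partial_x\log(Ep).$$
Here $b=-xr+O(s^{-1/2})$ and $b_x\le-r+O(1/s)\le-|x|/2$. Hence
$$b(x,t)-b(y,t)\le-\tfrac18(x-y)^2\qquad(x\ge y).\tag{5.3}$$

Consider the diffusion $d\xi=\theta^{-1}b(\xi,t)\,dt+\sqrt{2/\theta}\,dB$. The function $W=e^{|x|^3/4}$ satisfies $W''+bW'\le CW$. Thus ξ does not explode, and $\mathbb EW(\xi)$ is bounded over stopping times in any bounded time interval.

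Since $\psi_0(t)\in\mathcal S$, we have $0\le R\le Ce^{|x|^3/5}$ locally uniformly in $t$. This supplies the uniform integrability needed in Itô's formula, so
$$R(x,t)=\mathbb E_{x,t}\Big[R(\xi_{t'},t')\exp\Big(\theta^{-1}\int_t^{t'}\varepsilon\Big)\Big],\qquad t<t'\le t_0.\tag{5.4}$$

By (5.3), two copies of ξ driven by the same noise are within $8\theta/\Delta$ of each other after time Δ, whatever their starting points. Compare with the copy started at 0, and use $e^{(|x|+8\theta)^3/5}\le CW(x)$. This shows that $R(\cdot,t_0-1)$ is bounded. Since $\sup_x|\varepsilon|$ is integrable, (5.4) then shows that $R$ is bounded on $t\le t_0-1$.

Now run two copies with the same noise for time $\frac12$, and then with independent noises for time $\frac12$, joining them if they meet. At the start of the second stage their distance is at most $16\theta$, and the drift can only reduce it. So they meet with probability at least some $\delta>0$, uniformly in the starting data. By (5.4),
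$$\operatorname{osc}R(\cdot,t)\le(1-\delta)\operatorname{osc}R(\cdot,t+1)+Cs^{-1-\nu}.$$
Thus $\operatorname{osc}R(\cdot,t)=O(s^{-1-\nu})$. Applying (5.4) again, $R(x,t_1)=R(0,t)+O(s^{-\nu})$ for all $x$ and all $t_1\le t$. Consequently there is a constant $R_\infty$ with
$$R(x,-s)=R_\infty+O(s^{-\nu})\qquad\text{uniformly in }x.$$

**The constant.** For $|x|\le s^{-1/4}$,
$$e^{-V/2}G=(1+o(1))\,\pi^{1/4}2^{1/8}Z_{\mu_0}^-\Omega_s^-$$
uniformly. Since $\pi^{1/4}\psi_0=Re^{-V/2}G$, (4.3) gives $R_\infty=2^{-1/8}\kappa_0$.

As $x\to+\infty$, we have $w\to1$, $\ E\to2^{3/2-\theta}$ and $V/2-r^3/6\to0$. Therefore
$$\mathcal F(+\infty,-s)=2^{11/8-\theta}\kappa_0\,s^\gamma\exp\Big(-\frac{s^3}{12\theta}+\frac{\sqrt2}3(1-\theta^{-1})s^{3/2}\Big)\big(p(1,s)+O(s^{-\nu})\big).$$
Replace $s$ by $\theta^{2/3}s$, as in (2.1). This is Theorem 1, with $\ell_j^-=\theta^{-j}p_j(1)$ and
$$\chi=\log\kappa_0+\Big(\frac{11}8-\theta\Big)\log2+\frac23\gamma\log\theta.$$
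Lemma 7 turns this into the stated formula. ∎

## 6. Proof of Theorem 2

We first determine $\mathcal F_2$ for large $t$, and then use (4.2) twice. Again $\nu=3J/2$. For $x\ge0$ put
$$\Phi=V+\tfrac23t^{3/2}=\tfrac13(x-\sqrt t)^2(x+2\sqrt t),\qquad z=t^{1/4}(x-\sqrt t),\qquad\Theta=t^{(1-\theta)/2}e^{-\frac43t^{3/2}}.$$
Apply Lemma 5(2) to $\psi_2=K_{2\theta}\psi_3$. It shows that $0\le\mathcal F_2\le C\Theta e^{\Phi/2}$, and that $\mathcal F_2/\Theta\to1$ uniformly for bounded $z$.

**An approximate solution.** In this section let $w=2\sqrt t/(x+\sqrt t)\in(0,2]$ and $D=w\partial_w-2\theta$. For $p=p(w,t)$, direct differentiation gives
$$\frac{\mathcal L_{2\theta}(\Theta w^{-2\theta}p)}{\Theta w^{-2\theta}}=\theta p_t+2\sqrt t\,(1-w)p_w+\frac{\mathcal Mp}t,$$
$$\mathcal M=\tfrac14\big[w^2D(D+1)+\theta(2-w)D\big]+\tfrac12\theta(1-\theta).$$
Since $(\mathcal M1)(1)=0$, we can define polynomials $p_j$ by $p_0=1$ and
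$$2(w-1)p_{j+1}'=(\mathcal M-\tfrac32j\theta)p_j,\qquad\big((\mathcal M-\tfrac32j\theta)p_j\big)(1)=0.\tag{6.1}$$
Let $p=\sum_{j=0}^Jt^{-3j/2}p_j$ and $G=\Theta w^{-2\theta}p$. For $x\ge0$ and $t\ge t_0$, with $t_0$ large, we have $G>0$. Moreover, $\varepsilon=\mathcal L_{2\theta}G/G$ satisfies $|\varepsilon|\le\bar\varepsilon:=Ct^{-1-\nu}$.

**Comparison.** The ratio $R=\mathcal F_2/G$ satisfies $\mathcal AR=0$, where
$$\mathcal A=\theta\partial_t+\partial_x^2+\big(t-x^2+2G_x/G\big)\partial_x+\varepsilon.$$
Let $W=e^{3\Phi/4}$. We have $R\le Ce^{\Phi/2}$, and $R\to1$ for bounded $z$. Hence
$$\delta_T:=T^{-1}+\sup_{x\ge0}\frac{|R(x,T)-1|}{W(x,T)}\longrightarrow0\qquad(T\to\infty).$$
Using $G_x/G=O(1/(x+\sqrt t))$, we find
$$\mathcal AW\le\sqrt t\,\big(-\tfrac3{16}z^2+C|z|+2\big)W\le\sqrt t\,(C_2-W).$$
On $t_0\le t\le T$ define
$$m(t)=t^{-\nu-3/2}+\delta_Te^{-\frac2{3\theta}(T^{3/2}-t^{3/2})},\qquad l(t)=\frac1\theta\int_t^T\big(C_2\sqrt{t'}\,m+2\bar\varepsilon\big)dt'.$$
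Then $\theta m'\le\sqrt t\,m$. Also $l\le C(t^{-\nu}+\delta_T)\le1$ when $t_0$ and $T$ are large. Consequently
$$\mathcal A(mW+l)\le-\bar\varepsilon\le-|\mathcal A(R-1)|.$$

The inequality $|R-1|\le mW+l$ holds at $t=T$ and for large $x$. It also holds at $x=0$, where $\Phi=\frac23t^{3/2}$. By the maximum principle it holds throughout. Letting $T\to\infty$ gives $|R-1|\le C_3t^{-\nu}$ on the curve $x=\sqrt t$.

Repeat the comparison on the region $x\ge\sqrt t$, omitting the first term of $m$ and adding $C_3t^{-\nu}$ to $l$. Letting $T\to\infty$ now gives
$$\mathcal F_2=G\,(1+O(t^{-\nu}))\qquad\text{uniformly for }x\ge\sqrt t.\tag{6.2}$$

**The tail.** By (4.2) and Lemma 6,
$$\mathcal F_x(x,t)=\frac1\pi\int_x^\infty\Big(\frac{y-x}2\Big)^\theta e^{V(x)-V(y)}\mathcal F_2(y,t)\,dy.$$
Replace $\mathcal F_2$ by $G$ and substitute $y=x+\xi/x^2$. As $x\to\infty$, the right side multiplied by $x^2$ then converges, locally uniformly in $t$, to
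$$\mathcal D(t)=\frac{\Gamma(1+\theta)}{\pi8^\theta}\,t^{(1-3\theta)/2}e^{-\frac43t^{3/2}}p(0,t).$$
Integrate $\mathcal L_0\mathcal F=0$ over $[x,x+1]\times[t,T]$. Let $x\to\infty$ and then $T\to\infty$. The term $\mathcal F_{xx}$ contributes nothing, since $\mathcal F_x\to0$. With (6.2) we obtain
$$\theta\big(1-\mathcal F(+\infty,t)\big)=(1+O(t^{-\nu}))\int_t^\infty\mathcal D(t')\,dt'.$$
Repeated integration by parts gives an expansion of $1-\mathcal F(+\infty,t)$ in powers of $t^{-3/2}$, with leading term
$$\frac{\Gamma(\theta)}{2\pi8^\theta}\,t^{-3\theta/2}e^{-\frac43t^{3/2}}.$$
Setting $t=\theta^{2/3}s$ proves Theorem 2. ∎

For example, (6.1) gives $p_1(0)=(-39\theta^2+27\theta-5)/24$. Hence $\ell_1^+=-(39\theta^2-9\theta+5)/(24\theta)$, as predicted in [BN].

## 7. Proof of Theorem 3

Let $\theta=n$. We use the Baik–Rains functions $f(x,t)$ and $g(x,t)$, which have the following known properties ([BR], [FIKN], [BV, Theorem 1.9 and §5]).

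* They solve the Lax pair
$$\begin{aligned}f_x&=u^2f-(xu+u')g,&\qquad f_t&=ug,\\ g_x&=(u'-xu)f+(x^2-t-u^2)g,&g_t&=uf-xg.\end{aligned}\tag{7.1}$$
* They satisfy $g(x,t)=e^{V(x)}f(-x,t)$.
* As $x\to+\infty$, they have asymptotic series $\hat f=\sum f_jx^{-j}$ and $\hat g=\sum g_jx^{-j}$, with $f_0=1$ and $g_0=0$. These expansions are locally uniform in $t$ and may be differentiated termwise.
* $F_2(t)f(x,t)$ is the solution in Theorem BV for $\theta=1$.

The last property and the equations for $f_t,g_t$ show that the coefficients obey (1.1). With Lemma 6, it also gives $0\le f\le1$.

**Step 1: the solution of (1.2).** The case $n=1$ of the theorem is the identity $F_2'=vF_2$, so let $n\ge2$. In the variables $y_m=t^{m/2}b_m$, $0\le m\le n-2$,
$$ny'=\sqrt t\,\big(\mathsf J+O(t^{-3/2})\big)y-(n-1)ua\,\mathbf e_0,\qquad(\mathsf Jy)_m=(n-1-m)y_{m-1}+(m+1)y_{m+1},$$
where $y_{-1}=y_{n-1}=0$. The matrix $\mathsf J$ is nonnegative, and every column sums to $n-2$. For large $t\le t'$, the propagator $S(t,t')$ of the homogeneous equation therefore has $\ell^1$ norm at most
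$$e^{\eta_0(t'^{3/2}-t^{3/2})},\qquad\eta_0=\frac{2(n-1)}{3n}<\frac23.$$
Fix $\eta\in(\eta_0,\frac23)$. The solutions with $a\to1$ and $y=O(e^{-\eta t^{3/2}})$ are exactly the fixed points of
$$y(t)=\frac{n-1}n\int_t^\infty S(t,t')\,ua\,\mathbf e_0\,dt',\qquad a(t)=1-\frac1n\int_t^\infty\Big(va-\sum_mg_{m+1}b_m\Big)dt'.$$
For large $t_0$ this map is a contraction in the norm $\sup_{t\ge t_0}(|a|+e^{\eta t^{3/2}}|y|)$. The first equation improves the decay of the fixed point to $y=O(e^{-\frac23t^{3/2}})$. This proves existence and uniqueness. The solution extends to $\mathbb R$ because the system is linear.

**Step 2: a solution of the PDE.** Write $\check f(x)=\hat f(-x)$ and $\check g(x)=\hat g(-x)$. Both $(\hat f,\hat g)$ and $e^V(\check g,\check f)$ are formal solutions of (7.1). Liouville's formula gives $\hat f\check f-\hat g\check g=1$.

To polynomials $Q,P$ in $x$ associate the formal Laurent series
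$$A=Q\hat f+P\hat g,\qquad B=Q\check g+P\check f.$$
Then
$$Q=A\check f-B\hat g,\qquad P=B\hat f-A\check g.\tag{7.2}$$
Let a subscript $+$ denote the polynomial part. The map $(Q,P)\mapsto(A_+,B_+)$ is the identity plus a map that lowers degrees, so it is bijective. Choose $Q,P$ so that
$$A_+=a,\qquad B_+=\sum_{m=0}^{n-2}b_mx^m.$$
Explicitly, $Q=a-(B_+\hat g)_+$ and $P=(B_+\hat f)_+$.

The coefficients of $x^{-1}$ in (7.2) vanish. This gives
$$[x^{-1}]A=-va+\sum_mg_{m+1}b_m,\qquad[x^{-1}]B=-ua-\sum_mf_{m+1}b_m=b_{-1}.$$

By (7.1), $\mathcal L_0(Qf+Pg)=\tilde Qf+\tilde Pg$ for certain polynomials $\tilde Q,\tilde P$. The same identity holds for the two formal solutions. So the series associated with $(\tilde Q,\tilde P)$ are
$$\tilde A=\mathcal L_0A,\qquad\tilde B=e^{-V}\mathcal L_0(e^VB)=nB_t+B_{xx}+(x^2-t)B_x-(n-2)xB.$$
Now $\tilde A_+=na'+[x^{-1}]A$. For $m\ge0$,
$$[x^m]\tilde B=nb_m'-(n-1-m)b_{m-1}-(m+1)tb_{m+1}+(m+1)(m+2)b_{m+2},$$
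which vanishes identically when $m\ge n-1$. Thus (1.2) says exactly that $\tilde A_+=\tilde B_+=0$. By bijectivity, $\tilde Q=\tilde P=0$.

Hence $\tilde{\mathcal F}=Qf+Pg$ satisfies $\mathcal L_0\tilde{\mathcal F}=0$. It tends to $a(t)$ as $x\to+\infty$. By the reflection identity, it tends to 0 as $x\to-\infty$.

**Step 3: identification.** Differentiating the PDE gives $\mathcal L_{-2}\tilde{\mathcal F}_x=0$. Therefore
$$\tilde\psi(x,t)=e^{V(x)/2}\tilde{\mathcal F}_x(-x,t)$$
satisfies $(E_{\mu_1})$.

The functions $e^{-V/2}f$ and $e^{-V/2}g$ are reflections of one another, and both decay rapidly at $+\infty$. By (7.1) they are smooth $\mathcal S$-valued functions of $t$. Hence so is $\tilde\psi$.

For $x,t\ge0$ we have $g\ge0$ and $g_t\le|u|$, so $g$ is bounded on this quadrant. By reflection,
$$e^{-V(x)/2}(f+g)\le Ce^{-V(|x|)/2}\qquad(x\in\mathbb R,\ t\ge0).$$

As $t\to+\infty$, the coefficients of $Q-a$ and of $P$ are at most $t^{O(1)}e^{-\frac23t^{3/2}}$. By (7.1), $\tilde{\mathcal F}_x=Q_1f+P_1g$ for polynomials $Q_1,P_1$ all of whose coefficients obey this bound. It follows that
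$$\|\tilde\psi(t)\|\le t^{O(1)}e^{-\frac23t^{3/2}}e^{\frac13t^{3/2}}=t^{O(1)}Z_{\mu_1}^+(t).$$

By Proposition 4(2), $\tilde\psi$ is a multiple of $\psi_1$. So $\tilde{\mathcal F}_x$ is a constant multiple of $\mathcal F_x$. Both functions $\tilde{\mathcal F}$ and $\mathcal F$ vanish at $x=-\infty$, so $\tilde{\mathcal F}$ is the same multiple of $\mathcal F$. The multiple is 1, because $a\to1$. We have proved
$$\mathcal F(x,t)=Q(x,t)f(x,t)+P(x,t)g(x,t).\tag{7.3}$$
Letting $x\to+\infty$ and using (2.1) gives Theorem 3. ∎

**A conjecture.** Li [Li] found numerically a distinguished solution for $n=3$, with parameter $c_1\approx3.217236287$. To the digits shown, this equals $3^{1/6}\Gamma(1/3)$, the value that matches the right tail of $F_{2/3}$ in Theorem 2. This suggests that $F_{2/n}(t)$ is the $a$-component of another solution of (1.2). For $n=2$ this is the classical formula for $F_1$. We do not prove it for $n\ge3$.
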